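\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Algebraic correspondences between K-equivalent orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\AA{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Chow}{\mathrm{Chow}}
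\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\sht}{\mathrm{sht}}
\newcommand{\ord}{\mathrm{ord}\,}
\newcommand{\chara}{\mathrm{char}\,}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We show that, over a perfect field of any characteristic, the orbifold cohomology groups of K-equivalent tame projective orbifolds are identified by an algebraic cycle. In particular they are isomorphic as Galois representations, without semisimplification.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the isomorphisms that motivic integration produces between cohomology groups of birational varieties and stacks. Kontsevich proved that K-equivalent smooth projective varieties over $\CC$ have isomorphic rational Hodge structures. After work of Lupercio and Poddar \cite{LP} and his own \cite{Twisted}, Yasuda \cite{DM} extended this to the orbifold cohomology of Deligne-Mumford stacks. Over a finite field, and assuming that a smooth tame common model exists, he obtained an isomorphism between the \emph{semisimplifications} of the $\ell$-adic orbifold cohomology groups.

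These isomorphisms come from counting simple constituents, and the proofs attach no geometry to them. Wang \cite{Wang} conjectured that for varieties there is a geometric source: a correspondence, made of the graph of the birational map and degenerate terms, that is an isomorphism of Chow motives. We construct correspondences that are isomorphisms on cohomology, for orbifolds and in every characteristic.

Let $k$ be a perfect field. By an \emph{orbifold} we mean a smooth proper tame Deligne-Mumford stack $\cX$ of pure dimension over $k$ that has a projective coarse moduli space $X$ and contains a scheme as a dense open substack. There is a unique $\QQ$-divisor $B$ on $X$ such that $K_X+B$ pulls back to $K_\cX$. Two orbifolds $\cX$ and $\cX'$ are \emph{K-equivalent} if there are a normal variety $Y$ and proper birational morphisms $f:Y\to X$ and $f':Y\to X'$ such that
\begin{equation}\label{eq-K}
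 f^*(K_X+B)=(f')^*(K_{X'}+B').
\end{equation}
Here the canonical divisors are defined by the same rational form. We do not ask that $Y$ be smooth.

Let $\cJ_0\cX$ be the stack of twisted $0$-jets of \cite{DM}, which is a form of the inertia stack. Each connected component $\cV$ has a shift number $\sht(\cV)\in\QQ$, and its coarse moduli space $\bar\cV$ has a Chow motive $h(\bar\cV)$ with rational coefficients. For a rational number $0\le\alpha<1$, we put
\[
 h_\alpha(\cX):=\bigoplus_{\sht(\cV)-\alpha\in\ZZ} h(\bar\cV)\otimes\LL^{\sht(\cV)-\alpha}.
\]
The orbifold cohomology is the sum of the realizations of the $h_\alpha(\cX)$, each formally twisted by $\LL^\alpha$. Keeping the $\alpha$ apart makes fractional Tate twists unnecessary.

\begin{thm}\label{thm-main}
Let $\cX$ and $\cX'$ be K-equivalent orbifolds over $k$. For every $\alpha$, there are morphisms of Chow motives with rational coefficients
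\[
 T:h_\alpha(\cX)\to h_\alpha(\cX'),\qquad T':h_\alpha(\cX')\to h_\alpha(\cX)
\]
whose $\ell$-adic realizations are inverse to each other for all primes $\ell\ne\chara k$. Given finitely many Weil cohomology theories, we can choose $T$ to be an isomorphism in each of them as well.
\end{thm}

For varieties, we can give the correspondence the shape that Wang predicted and also control the torsion.

\begin{thm}\label{thm-graph}
Let $X\dashrightarrow X'$ be a K-equivalence of smooth projective varieties of dimension $d$ over $k$. Let $\Gamma\subset X\times X'$ be the closure of its graph, and let $Z\subset X$ and $Z'\subset X'$ be nowhere dense closed subsets such that the map induces $X\setminus Z\cong X'\setminus Z'$. For every finite set $S$ of primes different from $\chara k$, there is an integral $d$-cycle $\Theta$ on $Z\times Z'$ such that
\[
 (\Gamma+\Theta)_*:H^*(X_{\bar k},\ZZ_\ell)\to H^*(X'_{\bar k},\ZZ_\ell)
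\]
is bijective for all $\ell\in S$.
\end{thm}

We now list some consequences. The first is immediate from the theorems, because algebraic cycles over $k$ commute with the Galois action.

\begin{cor}\label{cor-Galois}
For K-equivalent orbifolds, the $\ell$-adic realizations of $h_\alpha(\cX)$ and $h_\alpha(\cX')$ are isomorphic graded representations of $\Gal(\bar k/k)$. For K-equivalent smooth projective varieties, the Galois modules $H^i(X_{\bar k},\ZZ_\ell)$ and $H^i(X'_{\bar k},\ZZ_\ell)$ are isomorphic.
\end{cor}

\begin{cor}\label{cor-conj}
Each of the following holds for a smooth projective variety $X$ if and only if it holds for a K-equivalent one:
\begin{enumerate}
\item $H^i(X_{\bar k},\QQ_\ell)$ is a semisimple Galois representation;
\item the Galois invariants of $H^{2i}(X_{\bar k},\QQ_\ell(i))$ are spanned by algebraic cycles;
\item the $\ell$-adic K\"unneth projectors are algebraic;
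\item numerical equivalence agrees with $\ell$-adic homological equivalence in codimension $i$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor-abelian}
Let $k$ be finite, and let $G$ be a finite group of order prime to $\chara k$ acting faithfully on the underlying variety of an abelian variety $A$ over $k$. Then the Frobenius acts semisimply on the $\ell$-adic cohomology of every smooth projective variety K-equivalent to $[A/G]$.
\end{cor}

\begin{rem}
These results fall short of Wang's conjecture. We do not prove that $T$ is invertible modulo rational equivalence, and $T$ is not canonical. In characteristic $p$, we prove nothing about Hodge numbers or $p$-torsion. Annala, Satriano and Sundbo \cite{ASS} treat these for varieties, assuming resolution of singularities.
\end{rem}

The method is to let motivic integrals take values in the Grothendieck group, for direct sums, of a category of motives in which the Krull-Schmidt theorem holds. Its ingredients are known. Euler characteristics with values in Chow motives are due to Gillet and Soul\'e \cite{GS}, and to Bondarko \cite{Bondarko,Bondarko-p} in the form that we use. Arapura and Kang \cite{AK} applied motivic integration to the generalized Hodge conjecture for K-equivalent varieties. Zargar \cite{Zargar} integrated with values in Voevodsky motives; he obtained isomorphisms of Galois representations up to semisimplification, and isomorphisms of motives assuming a motivic $t$-structure. Grothendieck groups for direct sums were used to retain integral information by Ekedahl \cite{Ekedahl} and in \cite{ASS}. In this way Satriano and Sundbo \cite{SS} proved that K-equivalent complex varieties have isomorphic integral cohomology groups.

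\subsection{Notation and convention}
The field $k$ is perfect, and $\ell$ is a prime different from its characteristic. A variety is a separated scheme of finite type over $k$.
\begin{itemize}
\item $\Lambda$ : the ring $\QQ$ or $\ZZ_{(\ell)}$
\item $\Chow(\Lambda)$ : the category of Chow motives with coefficients in $\Lambda$
\item $h(Y)$ : the cohomological motive of $Y$
\item $\LL$ : the Lefschetz motive, and also the class of $\AA^1_k$
\item $\DM(\Lambda)$ : Voevodsky's category of geometric motives over $k$
\item $K_0(\cA)$ : the Grothendieck group of an additive category $\cA$ for direct sums, or of a triangulated category for triangles
\end{itemize}

\section{Motives of varieties and orbifolds}

\subsection{Short review of motives}\label{subsec-review}

We use the following facts. None of them requires resolution of singularities.

\subsubsection{}
Every variety $V$ has an object $h_c(V)\in\DM(\Lambda)$, dual to its motive with compact support. A closed subvariety $W\subset V$ gives a triangle
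\[
 h_c(V\setminus W)\to h_c(V)\to h_c(W),
\]
and $h_c(V\times\AA^1)=h_c(V)\otimes\LL$. If $V$ is smooth of pure dimension $n$, then $h_c(V)=M(V)\otimes\LL^n$, where $M(V)$ is functorial for finite correspondences. The category $\Chow(\Lambda)$ is a full subcategory of $\DM(\Lambda)$, with $h(Y)=h_c(Y)$ for $Y$ smooth and projective. For Chow motives $P,Q$ and $i>0$, we have $\Hom(P,Q[i])=0$. See \cite{Voevodsky,Kelly,Bondarko-p}.

\subsubsection{}\label{fact-Bondarko}
Let $\cA\subset\Chow(\Lambda)$ be a full additive subcategory closed under direct summands, and let $\langle\cA\rangle$ be the thick subcategory of $\DM(\Lambda)$ that it generates. Then $K_0(\cA)\to K_0(\langle\cA\rangle)$ is an isomorphism \cite[\S 4.3, \S 5.2, \S 5.3]{Bondarko}.

\subsubsection{}\label{fact-CD}
For $\Lambda=\QQ$, there are categories of motives over base schemes, with the six operations and duality \cite{CD}. If $a$ is the structure morphism of $V$, then $h_c(V)=a_!\QQ$ and
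\[
 \Hom(h_c(V),\LL^n)=\Hom(\QQ,a^!\LL^n)=\CH_n(V)_\QQ.
\]
Pull-back along a finite or \'etale surjection is conservative, and pull-back along a finite universal homeomorphism is an equivalence. Constructible motives are compatible with limits of schemes along affine maps; we refer to this as continuity. For the quotient $q:U\to U/G$ by a finite group, $\QQ\cong(q_*\QQ)^G$.

\subsection{Motives with compact support}

Let $\cA_n\subset\Chow(\Lambda)$ consist of the direct summands of the motives of smooth projective varieties of dimension at most $n$.

\begin{lem}\label{lem-dim}
If $\dim V\le n$, then $h_c(V)\in\langle\cA_n\rangle$.
\end{lem}

\begin{proof}
We argue by induction on $n$. By localization, we may suppose that $V$ is smooth, affine and irreducible of dimension $n$, and we may shrink it. Take an alteration of a projective compactification of $V$ by a smooth projective variety $Y$, of degree invertible in $\Lambda$. It exists by de Jong's theorem \cite{deJong} if $\Lambda=\QQ$, and by Gabber's \cite{IT} if $\Lambda=\ZZ_{(\ell)}$.

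After shrinking $V$, its inverse image $U\subset Y$ is finite and flat over $V$. The transpose of the graph gives $M(V)\to M(U)$, and its composite with $M(U)\to M(V)$ is multiplication by the degree. Hence $h_c(V)$ is a direct summand of $h_c(U)$. The latter belongs to $\langle\cA_n\rangle$, because $h(Y)$ and $h_c(Y\setminus U)$ do.
\end{proof}

By \ref{fact-Bondarko}, we obtain a class
\[
 \chi(V):=[h_c(V)]\in K_0(\Chow(\Lambda)).
\]
It is additive in $V$, and it comes from $K_0(\cA_n)$ when $\dim V\le n$. We extend it to algebraic spaces of finite type by stratification.

\begin{lem}\label{lem-fibration}
Let $\Lambda=\QQ$ and let $f:W\to V$ be a morphism of varieties. Suppose that every geometric fiber is joined by a chain of finite universal homeomorphisms to a quotient of $\AA^n$ by a finite group. Then $\chi(W)=\chi(V)\LL^n$.
\end{lem}

\begin{proof}
By noetherian induction, it suffices to prove this over a nonempty open subset of $V$, with $V$ integral. Let $\eta$ be the generic point and $\bar\eta$ a geometric point over it. The fundamental cycle of $W_\eta$ gives a morphism $t:h_c(W_\eta)\to\LL^n$ of motives over $\eta$.

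An automorphism of $\AA^n$ fixes the fundamental cycle, so it acts trivially on $h_c(\AA^n)=\LL^n$. Therefore $h_c(W_{\bar\eta})\cong\LL^n$ by \ref{fact-CD}. Over $\bar\eta$, the morphism $t$ is a nonzero element of $\Hom(\LL^n,\LL^n)=\QQ$, hence an isomorphism. By continuity and conservativity, $t$ is an isomorphism over $\eta$. By continuity again, $f_!\QQ\cong\LL^n$ over a nonempty open subset of $V$. We conclude by taking the direct image with compact support.
\end{proof}

\subsection{Orbifold motives}

The connected components of $\cJ_0\cX$ are smooth Deligne-Mumford stacks, finite over $\cX$ \cite[\S 2]{DM}. Their coarse moduli spaces are therefore projective and have quotient singularities. The following well-known lemma completes the definition of $h_\alpha(\cX)$.

\begin{lem}
Let $V$ be an irreducible projective variety that is \'etale locally the quotient of a smooth variety by a finite group. Then $h(V):=h_c(V)\in\DM(\QQ)$ is a Chow motive.
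\end{lem}

\begin{proof}
Put $n=\dim V$, and let $\phi:\QQ\to a^!\LL^n$ be given by the fundamental cycle. If $g:Y\to V$ is proper, surjective and generically finite, with $Y$ smooth of pure dimension $n$, then the composite
\begin{equation}\label{eq-trace}
 \QQ\to g_*\QQ\cong g_*g^!a^!\LL^n\to a^!\LL^n
\end{equation}
is $\deg(g)\phi$.

Apply this first, \'etale locally, to a quotient map $U\to U/G$. The first arrow is the inclusion of the $G$-invariants and, dually, the last is the projection onto the coinvariants. Hence $\phi$ is an isomorphism. Next take for $g$ a smooth projective alteration of $V$. Then (\ref{eq-trace}) shows that $\QQ$ is a direct summand of $g_*\QQ$, so $h(V)$ is a direct summand of $h(Y)$.
\end{proof}

The $\ell$-adic realization of $h(V)$ is $H^*(V_{\bar k},\QQ_\ell)$.

\section{Motivic integration and homological motives}

\subsection{A category with cancellation}

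We fix a triple $(\Lambda,R,H)$ of one of the following two kinds.
\begin{enumerate}
\item $\Lambda=\QQ$, and $H$ is a Weil cohomology theory with coefficient field $R$.
\item $\Lambda=\ZZ_{(\ell)}$, $R=\ZZ_\ell$ and $H(Y)=H^*(Y_{\bar k},\ZZ_\ell)$.
\end{enumerate}
We trivialize the Tate twist. Then $H$ is an additive functor from $\Chow(\Lambda)$ to finitely generated graded $R$-modules, and tensoring with $\LL$ raises degrees by two.

\begin{defn}
Consider the category whose objects are Chow motives, and whose morphisms from $P$ to $Q$ are the $R$-linear combinations of the maps $H(u):H(P)\to H(Q)$ with $u\in\Hom(P,Q)$. We define $\Mot_H$ to be its idempotent completion.
\end{defn}

The passage to $R$-linear combinations matters. In positive characteristic, rational cycles modulo $\ell$-adic homological equivalence are not known to form a finite dimensional $\QQ$-vector space.

\begin{lem}\label{lem-KS}
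The group $K_0(\Mot_H)$ is free on the isomorphism classes of indecomposable objects. Two objects with the same class are isomorphic.
\end{lem}

\begin{proof}
Every endomorphism ring is a finite algebra over a field or over $\ZZ_\ell$, hence is semiperfect. Since idempotents split, every object is a finite direct sum of objects with local endomorphism rings. The Krull-Schmidt theorem says that the summands are unique up to order and isomorphism.
\end{proof}

\subsection{Completion of the Grothendieck group}

Fix a positive integer $r$, and put
\[
 K_H^{1/r}:=K_0(\Mot_H)\otimes_{\ZZ[\LL^{\pm1}]}\ZZ[\LL^{\pm1/r}].
\]
This group has a basis consisting of the elements $[P]\LL^\alpha$, with $P$ indecomposable and $\alpha\in\frac1r\ZZ\cap[0,1)$. The functor $H$ is faithful on $\Mot_H$, so $H(P)\ne0$. We define
\[
 \deg([P]\LL^\alpha):=\max\{i\mid H^i(P)\ne0\}+2\alpha .
\]

\begin{defn}
We define $\hat K_H^{1/r}$ to be the group of formal integral combinations of these basis elements in which, for every $m$, only finitely many terms have degree greater than $m$.
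\end{defn}

It contains $K_H^{1/r}$ as a subgroup. We write $\chi_H(V)$ for the image of $\chi(V)$ in it.

\subsection{Realization of motivic integrals}

We will use integrals with values in three places.
\begin{itemize}
\item The ring $\hat\cM^{1/r}$ is obtained from the Grothendieck ring of varieties by adjoining $\LL^{\pm1/r}$ and completing with respect to dimension.
\item The ring $(\hat\cM')^{1/r}$ of \cite{Wild} is defined in the same way, after imposing $\{W\}=\{V\}\LL^n$ for morphisms of the kind in Lemma \ref{lem-fibration}.
\item The semiring $\fS^{1/r}$ of \cite[\S 3]{DM} consists of the sums $\sum\{V_i\}\LL^{a_i}$ with $\dim V_i+a_i\to-\infty$. Two sums are identified if, modulo terms of arbitrarily small dimension, they differ by cutting, by finite universal homeomorphisms, and by fibrations of the same kind.
\end{itemize}

\begin{prop}\label{prop-realization}
The rule $\{V\}\LL^a\mapsto\chi_H(V)\LL^a$ defines an additive map
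\[
 \chi_H:\hat\cM^{1/r}\to\hat K_H^{1/r}
\]
that commutes with convergent sums. If $\Lambda=\QQ$, it also defines such maps on $(\hat\cM')^{1/r}$ and on $\fS^{1/r}$.
\end{prop}

\begin{proof}
If $P\in\cA_n$, then $H^i(P)=0$ for $i>2n$, and the same is true of the direct summands of $P$ in $\Mot_H$. By Lemma \ref{lem-dim}, the element $\chi_H(V)\LL^a$ therefore involves only basis elements of degree at most $2(\dim V+a)$. Hence the additive map $\chi_H$ extends to the completion. When $\Lambda=\QQ$, it respects the further relations by Lemma \ref{lem-fibration}, whose case $n=0$ covers universal homeomorphisms.
\end{proof}

\section{Birational geometry of orbifolds}

From now on, $r$ is a sufficiently divisible positive integer.

\subsection{The transformation rule and K-equivalence}

Let $X$ be a normal variety of dimension $d$, and $B$ a $\QQ$-divisor such that $m(K_X+B)$ is Cartier for some $m>0$. Define a fractional ideal $\cG$ by requiring that the image of $(\Omega^d_X)^{\otimes m}$ in the sheaf of rational pluricanonical forms be $\cG\cdot\cO_X(m(K_X+B))$. The \emph{stringy motive} of the pair is
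\[
 M_{st}(X,B):=\int_{J_\infty X}\LL^{(1/m)\ord\cG}\,d\mu_X .
\]
We need three forms of the transformation rule.
\begin{enumerate}
\item[(A)] Let $\pi:\cX\to X$ be a tame proper birational morphism from a smooth Deligne-Mumford stack to a reduced variety. Then a function $F$ on $J_\infty X$ is measurable if and only if $F\circ\pi_\infty$ is, and in that case
\[
 \int F\,d\mu_X=\int(F\circ\pi_\infty)\,\LL^{-\ord\Jac_\pi+\fs_\cX}\,d\mu_\cX
\]
in $\fS^{1/r}\cup\{\infty\}$. Here $\fs_\cX$ is the shift number of the $0$-jet of a twisted arc \cite[Theorem 1.1]{DM}.
\item[(B)] If $(Y,C)\to(X,B)$ is a crepant proper birational morphism of normal pairs, then $M_{st}(Y,C)=M_{st}(X,B)$ in $(\hat\cM')^{1/r}\cup\{\infty\}$ \cite[Theorem 1.2]{Wild}.
\item[(C)] K-equivalent smooth projective varieties have the same class in $\hat\cM^{1/r}$ \cite[Theorem C]{dFM}.
\end{enumerate}

\begin{prop}\label{prop-iso}
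Let $\cX$ and $\cX'$ be K-equivalent orbifolds. If $H$ is of the second kind, suppose that they are varieties. Then $h_\alpha(\cX)\cong h_\alpha(\cX')$ in $\Mot_H$ for every $\alpha$.
\end{prop}

\begin{proof}
Suppose first that $\Lambda=\QQ$. Let $\pi:\cX\to X$ be the morphism to the coarse moduli space. The image of $\pi^*\Omega_X^d\to\omega_\cX$ is $\Jac_\pi\cdot\omega_\cX$, and $\pi^*(K_X+B)=K_\cX$. Hence $\cG\cO_\cX=(\Jac_\pi)^m$. Rule (A) gives
\[
 M_{st}(X,B)=\int\LL^{\fs_\cX}\,d\mu_\cX=\sum_{\cV\subset\cJ_0\cX}\{\bar\cV\}\LL^{\sht(\cV)} .
\]
In particular the integral converges, and
\begin{equation}\label{eq-volume}
 \chi_H(M_{st}(X,B))=\sum_\alpha[h_\alpha(\cX)]\LL^\alpha .
\end{equation}
The stringy motive is given by the same series of measures of cylinders in $\fS^{1/r}$ and in $(\hat\cM')^{1/r}$, so its image under $\chi_H$ can be computed in either.

Let $Y$ be as in (\ref{eq-K}), and define $C$ by $K_Y+C=f^*(K_X+B)$. Both $f$ and $f'$ are crepant for the pair $(Y,C)$. By (B) and Proposition \ref{prop-realization}, the right side of (\ref{eq-volume}) is the same for $\cX$ and $\cX'$. It lies in the subgroup $K_H^{1/r}$. Comparing the coefficients of $\LL^\alpha$, we find
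\[
 [h_\alpha(\cX)]=[h_\alpha(\cX')]\in K_0(\Mot_H),
\]
and Lemma \ref{lem-KS} gives the isomorphism.

For a variety $X$, we have $h_0(X)=h(X)$, and $h_\alpha(X)=0$ for $\alpha\ne0$. If $H$ is of the second kind, the same argument applies with (C) in place of (A) and (B).
\end{proof}

\subsection{Correspondences with rational coefficients}

The isomorphism just obtained has coefficients in $R$ and depends on $H$. To remove the dependence on $\ell$, we use the theorem of Katz and Messing \cite[Theorem 2]{KM}. It says that for a geometrically connected smooth projective variety over a finite field, the characteristic polynomial of an algebraic self-correspondence on each $\ell$-adic cohomology group has rational coefficients and is independent of $\ell$.

\begin{lem}\label{lem-KM}
Let $u$ be an endomorphism of $M\in\Chow(\QQ)$ whose $\ell$-adic realization is bijective for one $\ell$. Then there is $Q\in\QQ[t]$ such that the $\ell$-adic realization of $uQ(u)$ is the identity for every $\ell$.
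\end{lem}

\begin{proof}
Some Tate twist of $M$ is a direct summand of $h(Y)$, with $Y$ smooth and projective. Replacing $Y$ by the blow-up of a large projective space along $Y$, and twisting once more, we may suppose that $Y$ is geometrically connected. Extend $u$ by the identity on a complement.

The variety $Y$ and a cycle representing $u$ spread out over a finitely generated subring of $k$. Given two primes different from $\chara k$, specialize to a closed point where both are invertible. By smooth and proper base change and the theorem of Katz and Messing, the characteristic polynomial $P$ of $u$ on $H^*(Y_{\bar k},\QQ_\ell)$ lies in $\QQ[t]$ and is independent of $\ell$. The hypothesis gives $P(0)\ne0$. By the Cayley-Hamilton theorem, we can take $Q(t)=(1-P(t)/P(0))/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Add one $\ell$-adic theory to the given finite family of Weil cohomology theories. By Proposition \ref{prop-iso}, there are morphisms of Chow motives
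\[
 T_1,\dots,T_n:h_\alpha(\cX)\to h_\alpha(\cX')
\]
such that, for each $H$ in the family, some linear combination of the $H(T_i)$ is bijective. After a choice of bases, $\det(\sum c_iH(T_i))$ is then a nonzero polynomial in $c_1,\dots,c_n$ over a field of characteristic zero. Its rational zeros lie in a proper algebraic subset of $\QQ^n$. Choose $c\in\QQ^n$ outside these finitely many subsets, and put $T=\sum c_iT_i$.

Construct $T''$ in the opposite direction in the same way. Applying Lemma \ref{lem-KM} to $T''T$ and $TT''$, we see that $T$ is bijective on $\ell$-adic cohomology for every $\ell$. If $Q$ is the polynomial attached to $T''T$, then $T':=Q(T''T)T''$ induces the inverse.
\end{proof}

\begin{rem}
If $h_\alpha(\cX)$ and $h_\alpha(\cX')$ are finite dimensional in the sense of Kimura, then their homologically trivial endomorphisms are nilpotent \cite{Kimura}, and $T$ is an isomorphism of Chow motives. This nilpotence is the step that we cannot supply in general.
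\end{rem}

\subsection{The graph of the birational map}

\begin{proof}[Proof of Theorem \ref{thm-graph}]
Fix $\ell\in S$, and let $H$ be cohomology with coefficients in $\ZZ_\ell$. We use the same letter for a correspondence and its realization. Let $J$, $J'$ and $I$ be the $\ZZ_\ell$-modules spanned by the realizations of the $d$-cycles on $Z\times Z$, on $Z'\times Z'$ and on $Z\times Z'$ respectively.

The composite of two correspondences is represented by a cycle on the set-theoretic composite of their supports \cite[\S 8.1, \S 16.1]{Fulton}. Hence $J$ and $J'$ are closed under multiplication. The part of $\Gamma$ outside $Z\times Z'$ is the graph of $X\setminus Z\cong X'\setminus Z'$. It follows that $\Gamma J\subset I$, and that
\[
 j:=\Gamma^t\Gamma-1\in J,\qquad j':=\Gamma\Gamma^t-1\in J' .
\]
Moreover, $J'\theta J\subset I$ for every morphism $\theta:h(X)\to h(X')$ of $\Mot_H$.

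The endomorphism rings in $\Mot_H$ are profinite. Thus the limits
\[
 e:=\lim_{n\to\infty}j^{n!}\in J,\qquad e':=\lim_{n\to\infty}(j')^{n!}\in J'
\]
exist and are idempotent, and $j(1-e)$ and $j'(1-e')$ are topologically nilpotent. From $\Gamma j=j'\Gamma$ and $\Gamma^tj'=j\Gamma^t$, we get $\Gamma e=e'\Gamma$ and $\Gamma^te'=e\Gamma^t$. So $\Gamma$ and $\Gamma^t$ define morphisms between $(h(X),1-e)$ and $(h(X'),1-e')$. Their composites are $1+j$ and $1+j'$, which are invertible on these summands. Hence
\[
 \Gamma:(h(X),1-e)\to(h(X'),1-e')
\]
is an isomorphism in $\Mot_H$.

By Proposition \ref{prop-iso} and Lemma \ref{lem-KS}, there is also an isomorphism $\theta=e'\theta e$ from $(h(X),e)$ to $(h(X'),e')$. Put
\[
 \theta_\ell:=e'\theta e-\Gamma e\in I .
\]
Then $\Gamma+\theta_\ell=\Gamma(1-e)+\theta$ is an isomorphism from $H(X)$ to $H(X')$.

Finally we let $\ell$ vary. Choose integral $d$-cycles $\Theta_1,\dots,\Theta_n$ on $Z\times Z'$ such that $\theta_\ell=\sum_ic_{i,\ell}\Theta_i$ with $c_{i,\ell}\in\ZZ_\ell$, for each $\ell\in S$. Take integers $c_i$ with $c_i\equiv c_{i,\ell}\bmod\ell$ for all $\ell\in S$, and put $\Theta=\sum c_i\Theta_i$. By Nakayama's lemma, $\Gamma+\Theta$ is surjective on cohomology with coefficients in $\ZZ_\ell$. A surjection between isomorphic finitely generated $\ZZ_\ell$-modules is bijective.
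\end{proof}

\subsection{Galois representations and algebraic cycles}

\begin{proof}[Proof of Corollary \ref{cor-conj}]
Take $T$ and $T'$ as in Theorem \ref{thm-main}. They induce inverse isomorphisms that preserve degrees and commute with the Galois action, which proves (1). They send algebraic classes to algebraic classes, which proves (2). If $\pi_i$ is an algebraic K\"unneth projector of $X$, then $T\pi_iT'$ is one of $X'$, which proves (3).

For (4), let $z$ be a numerically trivial cycle on $X'$. Then $T'z$ is numerically trivial. If it is homologically trivial, then so is $TT'z$, which has the same cohomology class as $z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-abelian}]
An automorphism of a vector space in characteristic zero is semisimple if one of its positive powers is. So we may replace $k$ with a finite extension, and assume that $\cJ_0[A/G]$ is the disjoint union of the stacks $[A^g/C_g]$. Here $g$ runs over representatives of the conjugacy classes, and $C_g$ is the centralizer.

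Each $g$ is the composite of a group automorphism and a translation. Thus $A^g$, which is smooth by tameness, is either empty or a torsor under a closed subgroup of $A$. After a further extension of $k$, it is a disjoint union of abelian varieties. The Frobenius is semisimple on the cohomology of an abelian variety, by Weil's theorem. Hence it is semisimple on the $C_g$-invariants of $H^*(A^g_{\bar k},\QQ_\ell)$ and on their Tate twists, and therefore on the realization of $h_0([A/G])$. The assertion follows from Corollary \ref{cor-Galois}.
\end{proof}

\end{document}
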